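\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cK}{{\cal K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\wO}{\widetilde{\cal O}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\rmax}{r_{\max}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hspace*{\fill}\hbox{$\Box$}\medskip}

\begin{document}

\title{The Maximal Waring Rank of Ternary Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
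\maketitle

\begin{abstract}
In this paper we show that every complex form of degree $d\geq 2$ in three
variables is a sum of $\lfloor (d^2+2d+5)/4\rfloor$ powers of linear forms.
This number is optimal, and so we obtain the maximal Waring rank of ternary
forms in all degrees, as conjectured by De Paris. It was previously known for
$d\leq 5$. The main tool is an analogue, for curves of arbitrary genus, of
Sylvester's theorem on binary forms. We apply it to the normalization of an
apolar plane curve of degree at most $d/2+1$.
\end{abstract}

\tableofcontents

\section{Introduction}

The Waring rank of a form $F$ of degree $d$ is the least number of $d$-th powers
of linear forms whose sum is $F$. For a {\em general} form in any number of
variables it is given by the theorem of Alexander and Hirschowitz \cite{AH}.
Special forms can have higher rank, and much less is known about the number
$\rmax(n,d)$ of powers which suffices for {\em every} form of degree $d$ in $n$
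variables. The classical cases are those of quadrics and of binary forms, where
$\rmax(n,2)=n$ and $\rmax(2,d)=d$ (see \cite{CS}). Blekherman and Teitler
\cite{BlT} showed that the maximal rank is at most twice the generic one.

For ternary forms the problem has been solved one degree at a time. The maximal
rank is $5$ for cubics \cite{Se} and $7$ for quartics \cite{Kl,DP1}. For quintics
it is $10$, by results of De Paris \cite{DP2} and of Buczy\'nski and Teitler
\cite{BuT}. In arbitrary degree, Carlini, Catalisano and Geramita \cite{CCG} found
monomials of rank $\lfloor (d+1)^2/4\rfloor$. Forms of strictly greater rank were
constructed for odd $d$ in \cite{BuT} and for even $d$ in \cite{DP4}. Together
with an upper bound which De Paris \cite{DP3} obtained by arranging points along
$d$ lines, this gives
\[
\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor\;\leq\;\rmax(3,d)\;\leq\;
\left\lfloor\frac{d^2+6d+1}{4}\right\rfloor .
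\]
The ``patchwork conjecture'' of \cite{DP3} predicts that the left hand side is the
true value.

Our purpose is to prove this conjecture. We show (Theorem \ref{main}) that
\[
\rmax(3,d)=\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor
\qquad\mbox{\em for all } d\geq 2 .
\]

Instead of many lines we use a single curve. Every ternary form is apolar to an
integral curve of degree $\lfloor d/2\rfloor+1$, and we look for a decomposition
supported on it. For a line bundle of degree $e\geq 4g$ on a smooth curve of genus
$g$, we prove that a non-zero functional on its sections has rank at most
$\max\{\lceil e/2\rceil+1,\ e-2g+2-c\}$, where $c$ is the least degree of an
apolar divisor. For $g=0$ this follows from Sylvester's theorem. Ranks with
respect to linearly normal curves of higher genus were studied by Ballico and
Bernardi \cite{BB}. Our proof combines Clifford's theorem with a dimension count
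for apolar divisors. In the dictionary of Lange and Narasimhan \cite{LN} between
secant spaces and extensions, this is the usual count of line subbundles of a
bundle of rank two. The resulting estimate settles all forms which have no apolar
scheme of length at most $d$. The remaining forms are treated with curves of
smaller degree.

Section 2 fixes the language and states the classical results that we need. In
Section 3 we bound ranks on smooth curves and pass to singular plane curves by
means of the conductor. Section 4 contains the proof of the upper bound for
ternary forms. In Section 5 we recall, with a short proof, the known lower bound,
and list the values of $\rmax(3,d)$ in low degrees.

\section{Weights and apolar schemes}

In this section we describe decompositions of a form in terms of linear
functionals. The ground field is $\C$.

\subsection{Weights}

Let $X$ be a projective variety, $L$ a line bundle on $X$, and $F$ a linear
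functional on $H^0(X,L)$.

\begin{definition}
{\rm A subscheme $Z\subset X$ is {\bf apolar} to $F$ if $F$ is zero on all
sections vanishing on $Z$. The {\bf rank} $\rk F$ is the least length of a reduced
finite apolar scheme. The {\bf cactus rank} $c(F)$ is the least length of an
arbitrary finite apolar scheme.}
\end{definition}

\begin{definition}
{\rm A {\bf weight} at $p\in X$ is a linear functional on the stalk $L_p$ which
vanishes on $\fm_p^jL_p$ for some $j$. A weight $w$ on $X$ is a finite sum of
weights at points. Functions act on weights by $(hw)(s)=w(hs)$. We denote by
$Z(w)$ the finite scheme defined by the annihilator of $w$, and we call
$|w|:=\len Z(w)$ the {\bf length} of $w$. The weight $w$ {\bf represents} $F$ if
$w(s)=F(s)$ for all $s\in H^0(X,L)$.}
\end{definition}

A finite scheme $Z$ is apolar to $F$ if and only if $F$ is represented by a weight
$w$ with $Z(w)\subset Z$.

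\begin{remark}\label{gor}
{\rm The multiples of $w$ form a vector space of dimension $|w|$. Hence every
weight $w'$ with $Z(w')\subset Z(w)$ is a multiple of $w$, and $Z(w)$ is
Gorenstein. If $X$ is a smooth surface, it follows by a theorem of Serre that the
ideal of $Z(w)$ is locally generated by two elements (\cite{Ei}, Corollary 21.20).}
\end{remark}

\subsection{Binary and ternary forms}

Put $S=\C[x,y,z]$. By the apolarity pairing we identify ternary forms of degree
$d$ with functionals on $S_d=H^0(\PP^2,\cO(d))$. Powers of linear forms correspond
to evaluations at points, so that $\rk F$ is the Waring rank. For $h\in S_j$ we
write $h\circ F$ for the functional $u\mapsto F(hu)$ on $S_{d-j}$. The forms $h$
with $h\circ F=0$ span the apolar ideal $F^\perp$, and we set
$h_F(i)=\dim S_i/F^\perp_i$. A subscheme $Z$ is apolar to $F$ if and only if its
homogeneous ideal $I_Z$ is contained in $F^\perp$.

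The following three results will be used.

\begin{theorem}[Sylvester; see \cite{IK}, Theorem 1.44]\label{sylv}
Let $H\neq 0$ be a binary form of degree $D\geq 1$ and let $c=c(H)$. Then
$H^\perp$ is generated by two coprime forms of degrees $c$ and $D+2-c\geq c$.
Consequently $H$ has a reduced apolar divisor of degree $D+2-c$ avoiding any given
finite subset of $\PP^1$, and $\rk H\leq D$.
\end{theorem}

\begin{theorem}[\cite{St}, Theorem 4.2]\label{stan}
For a ternary form $G$ of degree $e$, the function $h_G$ is symmetric about $e/2$
and unimodal. Thus $h_G(i)\geq h_G(i-1)$ if $2i\leq e+1$, and
$h_G(i)\leq h_G(i-1)$ if $2i\geq e+1$.
\end{theorem}

\begin{theorem}[\cite{BGI}, Lemma 34]\label{indep}
A scheme of length at most $2a+1$ in $\PP^2$ imposes independent conditions on
$S_a$, unless it meets some line in a scheme of length at least $a+2$.
\end{theorem}

\section{Ranks on curves}

\subsection{Smooth curves}

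Let $X$ be a smooth connected projective curve of genus $g$, with canonical bundle
$K$, and let $L$ be a line bundle of degree $e\geq\max\{4g,1\}$. We use additive
notation for line bundles, and we put
\[
N=e-2g+2,\qquad r=\lceil e/2\rceil+1 .
\]
The assumption on $e$ gives $r\leq N-1$. Fix a non-zero functional $F$ on $H^0(L)$.

If $Z$ is an effective divisor of degree $m\leq N-1$, then $H^1(L-Z)=0$. Therefore
$F$ is represented by at most one weight supported on $Z$. In particular, any two
{\em distinct} weights $w,w'$ representing $F$ satisfy
\begin{equation}\label{two}
|w|+|w'|\geq N .
\end{equation}

\begin{definition}
{\rm Let $m\leq N-1$. The spaces $H^0(L-Z)^*$ form a vector bundle of rank
$e-g+1-m$ on the symmetric product $X^{(m)}$, and $F$ defines a section of it. The
zero scheme $W_m$ of this section is the {\bf scheme of apolar divisors}. For
$Z\in W_m$ we denote by $w_Z$ the unique weight on $Z$ which represents $F$.}
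\end{definition}

Every component of $W_m$ has dimension at least $2m-e+g-1$. The locus in $W_m$
where $|w_Z|\leq j$ is the image of $W_j\times X^{(m-j)}$, so it is closed. We
write $W_m^\circ$ for the open subset where $|w_Z|=m$.

By the residue pairing, weights are the same as principal parts of rational
sections of $K-L$. A weight $w$ with $Z(w)=Z$ is then a generator of
$(K-L+Z)|_Z$.

\begin{lemma}\label{tangent}
Let $Z\in W_m^\circ$ and $T=K-L+2Z$. The tangent space to $W_m$ at $Z$ is
isomorphic to $H^0(T)$. If $\dim_ZW_m=h^0(T)$ and $T$ is globally generated, then
$\rk F\leq m$.
\end{lemma}

\prf Put $w=w_Z$. The tangent space to $X^{(m)}$ at $Z$ is $H^0(\cO_Z(Z))$. Let
$Z_\varepsilon$ be the first order deformation given by a vector $\sigma$ in it.
For $s\in H^0(L-Z)$, the section $s+\varepsilon s_1$ vanishes on $Z_\varepsilon$
exactly when $s_1|_Z=\sigma s$, and then
$F(s+\varepsilon s_1)=\varepsilon\, w(\sigma s)$. So $\sigma$ is tangent to $W_m$
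if and only if $\sigma w\in H^0(T|_Z)$ is killed by the coboundary map to
$H^1(T-Z)=H^0(L-Z)^*$. This means that $\sigma w$ extends to a global section of
$T$. The extension is unique, since $H^0(T-Z)=H^1(L-Z)^*=0$. As multiplication by
$w$ is an isomorphism $\cO_Z(Z)\to T|_Z$, the first statement follows.

Under the additional assumptions $W_m$ is smooth at $Z$, and it has a tangent
vector $\sigma$ which generates $\cO_Z(Z)$. Take a holomorphic arc $Z_t$ in $W_m$
with this tangent vector. Near a point of multiplicity $j$ in $Z$, the divisor
$Z_t$ is given by a Weierstrass polynomial $\zeta^j+t\,b(\zeta)+O(t^2)$ with
$b(0)\neq 0$. It is an Eisenstein polynomial with respect to $t$, so its
discriminant is not identically zero. Thus $Z_t$ is a reduced apolar divisor for
small $t\neq 0$.\qed

\begin{lemma}\label{count}
Let $r\leq R\leq N-1$. If $F$ is represented by a weight $w$ with
\[
e-g+1-R<|w|\leq R,
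\]
then $\rk F\leq R$.
\end{lemma}

\prf Add points to $Z(w)$ to obtain a point of $W_R$, and let $Y$ be an
irreducible component of $W_R$ through it. For $\Gamma$ in a dense open subset of
$Y$ the length of $w_\Gamma$ has a constant value $m$, with $|w|\leq m\leq R$.
This subset lies in the image of $W_m^\circ\times X^{(R-m)}$. Hence there is a
$Z\in W^\circ_m$ with
\[
\dim_ZW_m\;\geq\;(2R-e+g-1)-(R-m)\;=\;R+m-e+g-1\;=:\;q .
\]
Our assumption gives $q\geq 1$. By Lemma \ref{tangent}, the bundle $T=K-L+2Z$ has
$h^0(T)\geq q$. Since $\deg T=2g-2-e+2m$, we also have
\[
q=\tfrac12\deg T+\left(R-\tfrac e2\right)\geq\tfrac12\deg T+1 .
\]
Two cases are possible.

{\it Case 1}: $H^1(T)\neq 0$. By Clifford's theorem (\cite{Ha}, IV.5.4),
$h^0(T)\leq\frac12\deg T+1$, with equality only if $T$ is trivial, canonical, or a
multiple of the hyperelliptic pencil. Here equality is forced. So $h^0(T)=q$ and
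$T$ is globally generated.

{\it Case 2}: $H^1(T)=0$. Then $h^0(T)=2m-e+g-1=q-(R-m)$. It follows that $m=R$
and $h^0(T)=q$. Moreover $\deg T\geq 2g$, so $T$ is again globally generated.

In both cases Lemma \ref{tangent} gives $\rk F\leq m\leq R$.\qed

\begin{theorem}\label{curve}
With the above notation, $\rk F\leq\max\{r,\ N-c(F)\}$.
\end{theorem}

\prf Put $c=c(F)$ and $R=\max\{r,N-c\}$, so that $R\leq N-1$.

We first check that $c\leq r$. The spans of the divisors of degree $r$ in
$\PP(H^0(L)^*)$ sweep out the image of a projective bundle over $X^{(r)}$, which
is closed. At a general point of the span of a general divisor $\Gamma$, its
tangent space contains the span of $2\Gamma$ (Terracini's lemma). The latter span
is the whole space, because $2r>e$. So every functional has an apolar divisor of
degree $r$.

Let $w$ be a weight of length $c$ representing $F$, and let $Z=Z(w)$. By Lemma
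\ref{count} we may assume that
\begin{equation}\label{small}
c\leq e-g+1-R .
\end{equation}
We shall construct a second weight to which the lemma applies. Put
\[
M=L-K-2Z,\qquad \deg M=N-2c,\qquad \delta=h^1(M).
\]
A general effective divisor $D$ of degree $\delta$ is disjoint from $Z$ and
satisfies $H^1(M+D)=0$. Denote by $s_Z$ and $s_D$ the canonical sections of
$\cO(Z)$ and $\cO(D)$. The restriction of $H^0(M+D+Z)$ to $Z$ is surjective. We
can therefore choose $t\in H^0(M+D+Z)$, without zeros on $Z$, such that the
rational section
\[
\eta=\frac{s_D}{s_Z\,t}
\]
of $K-L$ has principal part $w$ along $Z$. Let $-w'$ be the sum of its other
principal parts. By the residue theorem $w'$ represents $F$. We have $w'\neq w$
and $Z(w')\leq{\rm div}(t)$. Together with (\ref{two}) this gives
\[
N-c\leq|w'|\leq N-c+\delta .
\]
From (\ref{small}) and $2R>e$ we get $N-c\geq R-g+1>e-g+1-R$. It remains to see
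that $N-c+\delta\leq R$. This is clear if $\delta=0$. If $\delta>0$ and
$h^0(M)>0$, then Clifford's theorem for $K-M$ gives $\delta\leq g-\frac12\deg M$,
and hence
\[
N-c+\delta\leq N/2+g=e/2+1\leq R .
\]
If $h^0(M)=0$, then $\delta=g-1-\deg M$, and by (\ref{small})
\[
N-c+\delta=g-1+c\leq e-R\leq R .
\]
Now Lemma \ref{count}, applied to $w'$, proves the theorem.\qed

\begin{corollary}\label{any}
For every weight $w$ representing $F$ one has
\[
\rk F\leq\max\{r,\ |w|,\ N-|w|\}.
\]
\end{corollary}

\prf Either $|w|=c(F)$, or $N-c(F)\leq|w|$ by (\ref{two}).\qed

\subsection{Integral plane curves}\label{plane}

Let $F\neq 0$ be a ternary form of degree $d$, and let $C\subset\PP^2$ be an
integral curve of degree $a\leq d/2+1$ which is apolar to $F$. Denote by
$\nu:X\to C$ the normalization, by $g$ the genus of $X$, and by $\Delta$ the
conductor divisor on $X$. Thus $\nu^*\cO(a-3)=K+\Delta$ and
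$\deg\Delta=(a-1)(a-2)-2g$. The bundle $L=\nu^*\cO(d)$ has degree
$ad\geq 2a(a-1)\geq 4g$, and the numbers of the previous subsection become
\begin{equation}\label{numbers}
r=\lceil ad/2\rceil+1,\qquad N=ad-2g+2=a(d+3-a)+\deg\Delta .
\end{equation}
A weight $\psi$ on $X$ induces a weight $\nu_*\psi$ on $C$, which we also regard
as a weight on $\PP^2$.

\begin{definition}
{\rm A {\bf lift} of $F$ is a weight $\psi$ on $X$ such that $\nu_*\psi$
represents $F$.}
\end{definition}

\begin{proposition}\label{lift}
{\rm (i)} There is a lift $\psi$ with $\rk F\leq\max\{r,\ N-|\psi|\}$.

{\rm (ii)} Every lift $\psi$ satisfies $\rk F\leq\max\{r,\ |\psi|,\ N-|\psi|\}$.
\end{proposition}

\prf Since $C$ is apolar, $F$ is a functional on the subspace $H^0(C,\cO(d))$ of
$H^0(X,L)$. The lifts are the weights which represent some extension
$\widetilde F$ of $F$ to $H^0(X,L)$. As $\rk F\leq\rk\widetilde F$, the statements
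follow from \ref{curve} and \ref{any}.\qed

To compare the lengths of different lifts we use Rosenlicht's duality (see
\cite{Ser}, Chapter IV). For $p\in C$ let $\cO=\cO_{C,p}$, with maximal ideal
$\fm$, normalization $\wO$, conductor $\fc$ and field of fractions $\cK$. Fix a
trivialization of $\cO(d)$ and a generator $\omega$ of the dualizing module at
$p$. An element $\varphi\in\cK$ defines the functional
\[
h\longmapsto\sum_{q\in\nu^{-1}(p)}{\rm Res}_q(h\varphi\omega).
\]
In this way the weights on $X$ over $p$ are identified with $\cK/\fc$, the weights
on $C$ at $p$ with $\cK/\cO$, and $\nu_*$ with the natural projection. The weight
$\psi$ on $X$ defined by $\varphi$ has length $\dim(\varphi\wO+\fc)/\fc$. It
satisfies $Z(\psi)\geq\Delta$ over $p$ if and only if
$\varphi\wO+\fc\supset\wO$.

\begin{lemma}\label{steps}
Let $\mu$ be the largest multiplicity of a point of $C$. For every weight $\psi_0$
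on $X$ there are weights $\psi_1,\ldots,\psi_l$ such that
\[
\nu_*\psi_i=\nu_*\psi_0,\qquad|\psi_{i}|\leq|\psi_{i-1}|+\mu,\qquad
Z(\psi_l)\geq\Delta .
\]
\end{lemma}

\prf We change the weight over one singular point $p$ at a time. Let it be given
there by $\varphi$, and put $J_j=\varphi\wO+\fc+\fm^j\wO$ for $j\geq 0$. A general
linear combination $h_j$ of generators of $\fm^j$ satisfies
$(\varphi+h_j)\wO+\fc=J_j$, as one sees on each branch separately. Replacing
$\varphi$ by $\varphi+h_j$ does not change its class in $\cK/\cO$. For large $j$
we have $J_j=\varphi\wO+\fc$, while $J_0\supset\wO$. Finally
$\fm J_j\subset J_{j+1}\subset J_j$, so that
\[
\dim J_j/J_{j+1}\leq\dim\wO/\fm\wO={\rm mult}_pC\leq\mu .
\]
It suffices to let $j$ decrease to $0$.\qed

\begin{lemma}\label{cartier}
Let $\psi$ be a weight on $X$ with $Z(\psi)\geq\Delta$, and let $w=\nu_*\psi$. If
$Z(w)$ is a Cartier divisor on $C$, then $|\psi|=|w|+\deg\Delta$.
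\end{lemma}

\prf We compare the contributions of a point $p\in C$. If $p\notin Z(w)$, then
$\varphi\in\cO$, and so $\varphi\wO+\fc=\wO$. The length of $\psi$ over $p$ is
then $\dim\wO/\fc$, the degree of $\Delta$ over $p$.

Let $p\in Z(w)$, and let $v$ be a local equation of $Z(w)$. Then $\varphi=u/v$
with $u\in\cO$. The annihilator of $u$ in $\cO/v\cO$ is zero, so $u$ is a unit.
The length of $\psi$ over $p$ is therefore
\[
\dim v^{-1}\wO/\fc=\dim\wO/v\wO+\dim\wO/\fc=\dim\cO/v\cO+\dim\wO/\fc ,
\]
as required.\qed

\section{The upper bound}

Throughout this section $F$ is a non-zero ternary form of degree $d\geq 3$, and
\[
\tau=\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor
=\left\lfloor\frac{(d+1)^2}{4}\right\rfloor+1 .
\]
Note that $j(d+1-j)\leq\tau-1$ for every integer $j$. We prove that
$\rk F\leq\tau$, first when $c(F)>d$ and then when $c(F)\leq d$.

\subsection{Forms of large cactus rank}

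In this subsection we put
\[
a=\lfloor d/2\rfloor+1,\qquad k=\lceil d/2\rceil\geq 2,\qquad\Lambda=F^\perp_a .
\]
Since $\dim\Lambda\geq\dim S_a-\dim S_{d-a}$, we have the following values:
\begin{equation}\label{parity}
\begin{array}{llll}
d=2a-1: & k=a, & \tau=a^2+1, & \dim\Lambda\geq a+1;\\
d=2a-2: & k=a-1, & \tau=a^2-a+1, & \dim\Lambda\geq 2a+1 .
\end{array}
\end{equation}

\begin{lemma}\label{fat}
There is no point $p\in\PP^2$ with $\Lambda=(I_p^k)_a$.
\end{lemma}

\prf Otherwise the fat point defined by $I_p^k$ is apolar to $F$, and it contains
$Z(w)$ for a weight $w$ representing $F$. The inclusion is strict, because for
$k\geq 2$ the fat point is not Gorenstein. The fat point imposes independent
conditions on $S_a$. Hence $(I_{Z(w)})_a$ is strictly larger than
$(I_p^k)_a=\Lambda$, which contradicts $I_{Z(w)}\subset F^\perp$.\qed

\begin{lemma}\label{integral}
The linear system $\Lambda$ has no fixed component, and its general member is
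integral.
\end{lemma}

\prf Suppose that a form $u$ of degree $j\geq 1$ divides all elements of
$\Lambda$. Since $S_1F^\perp_{a-1}\subset\Lambda$, it also divides all elements of
$F^\perp_{a-1}$. Put $G=u\circ F$. For $i=a-1$ and $i=a$ we have
$F^\perp_i=u\,G^\perp_{i-j}$, and therefore
\[
h_F(a)-h_F(a-1)=j+h_G(a-j)-h_G(a-j-1).
\]
The form $G$ has degree $d-j$, and $2(a-j)\leq d-j+1$. By Theorem \ref{stan} the
right hand side is positive (also if $G=0$). By the same theorem the left hand
side is not positive, as $2a\geq d+1$. So there is no fixed component.

If the general member is not integral, then by Bertini's theorem $\Lambda$ is
composed with a pencil. Its elements are then homogeneous polynomials of some
degree $j\leq a$ in two forms of degree $a/j$, and $\dim\Lambda\leq j+1$. By
(\ref{parity}) this forces $d$ to be odd, $j=a$, and $\Lambda=(I_p^a)_a$ for some
point $p$. This is excluded by Lemma \ref{fat}.\qed

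We now fix a general member $C=\{f=0\}$ of $\Lambda$ and use the notation of
\S\ref{plane}. Let $\fb\subset\cO_{\PP^2}$ be the base ideal of $\Lambda$. The
curve $C$ is smooth away from the base points, and at each base point $p$ we have
\begin{equation}\label{general}
f\notin\fm_p\fb_p .
\end{equation}

\begin{lemma}\label{window}
The largest multiplicity $\mu$ of a point of $C$ satisfies $\mu\leq 2\tau-N+1$.
\end{lemma}

\prf For odd $d$ one finds $2\tau-N=a+2g$, and the statement is clear. For even
$d$ one finds $2\tau-N=2g$. Assume that $d$ is even and $\mu\geq 2g+2$.

Resolve the base points of $\Lambda$ by blowing up. The strict transform of $C$ is
smooth by Bertini's theorem, so it is $X$. Let $m_1=\mu,m_2,\ldots$ be the
multiplicities of $C$ at the centers of the blow-ups, where $m_1$ belongs to a
point $p\in\PP^2$. Then
\begin{equation}\label{genus}
2g=(a-1)(a-2)-\sum_i m_i(m_i-1).
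\end{equation}
The system $\Lambda$ cuts out on $X$ a line bundle of degree $a^2-\sum m_i^2$ with
at least $2a$ independent sections. This bundle is non-special, because
$g<\mu\leq a$. By the Riemann-Roch theorem $a^2-\sum m_i^2+1-g\geq 2a$. Using
(\ref{genus}), we can rewrite this as
\[
\sum_i m_i\leq a+g-1 .
\]
Put $b=a-\mu\geq 1$. Intersecting $C$ with the lines through $p$, we see that its
multiplicity is at most $b$ at every other point of $\PP^2$, and at every point of
the first infinitesimal neighborhood of $p$. Multiplicities do not increase under
blowing up, so $m_i\leq b$ for all $i\geq 2$. Moreover
$\sum_{i\geq 2}m_i\leq b+g-1$. Now (\ref{genus}) gives
\[
2g\geq(a-1)(a-2)-\mu(\mu-1)-(b-1)(b+g-1)=(b-1)(2\mu-1-g).
\]
As $2\mu-1-g>2g$, we conclude that $b=1$, that is, $\mu=a-1=k$. Thus
$\Lambda\subset(I_p^k)_a$. The latter space has dimension $2a+1$, so equality
holds by (\ref{parity}). This contradicts Lemma \ref{fat}.\qed

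\begin{proposition}\label{large}
If $\rk F>\tau$, then $c(F)\leq 2a-2\leq d$.
\end{proposition}

\prf By (\ref{numbers}) and (\ref{parity}) we have $r\leq\tau$. Proposition
\ref{lift} shows that some lift of $F$ has length less than $N-\tau$, and that no
lift has its length in the interval $[N-\tau,\tau]$. This interval contains at
least $\mu$ integers, by Lemma \ref{window}. Hence the lengths in the sequence of
Lemma \ref{steps} cannot jump over it. We obtain a lift $\psi$ with
\[
|\psi|<N-\tau,\qquad Z(\psi)=\Delta+P,\qquad P\geq 0 .
\]
For both parities of $d$ one has $a(d+3-a)-\tau=2a-1$. So (\ref{numbers}) gives
$\deg P\leq 2a-2$.

Put $w=\nu_*\psi$ and $Z=Z(w)$. We claim that $Z$ is a Cartier divisor on $C$. The
sheaf ${\cal J}=\nu_*\cO_X(-\Delta-P)$ is contained in the conductor, so it is an
ideal of $\cO_C$, and it annihilates $w$. Since $\deg P<2a$, we have
\[
H^1(C,{\cal J}(a-1))=H^1(X,K+\nu^*\cO(2)-P)=0 .
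\]
Thus the scheme defined by $\cal J$ imposes independent conditions on $S_{a-1}$,
and so does its subscheme $Z$. It follows that the ideal sheaf
$\cI_Z\subset\cO_{\PP^2}$ is $a$-regular, and that $\cI_Z(a)$ is globally
generated. Its sections belong to $\Lambda$, whence $\cI_Z\subset\fb$.

Let $p\in Z$ be a singular point of $C$. Then $p$ is a base point, and by
(\ref{general}) the element $f\in\cI_{Z,p}$ does not lie in $\fm_p\cI_{Z,p}$. By
Remark \ref{gor} we can write $\cI_{Z,p}=(f,v)$. This proves the claim.

Now Lemma \ref{cartier} gives $c(F)\leq|w|=\deg P\leq 2a-2$.\qed

\subsection{Forms of small cactus rank}

From now on the degree $a$ of the auxiliary curve is allowed to vary. We begin
with schemes which are not concentrated on a line.

\begin{proposition}\label{short}
Let $F$ be represented by a weight $w$ of length $n\leq d$. Let $a$ be an integer
with $n\leq 2a\leq d+1$, such that $Z=Z(w)$ meets every line in a scheme of length
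at most $a$. Then
\[
\rk F\leq a(d+3-a)-n .
\]
\end{proposition}

\prf If $a=1$, then $n=1$ and there is nothing to prove. Let $a\geq 2$. By Theorem
\ref{indep}, every scheme of length $n+1$ containing $Z$ imposes independent
conditions on $S_a$. Therefore $\cI_Z(a)$ is globally generated. By Remark
\ref{gor}, two general elements of $(I_Z)_a$ generate $\cI_Z$ at the points of
$Z$. In particular $Z$ is a Cartier divisor on a general member $C$ of $(I_Z)_a$.

{\it Case 1}: $C$ is integral. The map $\nu_*$ is surjective on weights. So by
Lemmas \ref{steps} and \ref{cartier} there is a lift $\psi$ of length
$n+\deg\Delta$. By (\ref{numbers}),
\[
N-|\psi|=a(d+3-a)-n\geq a(d+1-a).
\]
On the other hand,
\[
|\psi|\leq 2a+(a-1)(a-2)\leq a^2\leq a(d+1-a),
\]
and $r\leq a(d+1-a)$, because $a(d+1-a)-ad/2=a(d+2-2a)/2\geq 1$. The statement
follows from Proposition \ref{lift}(ii).

{\it Case 2}: $C$ is not integral. Then $(I_Z)_a$ is composed with a pencil, so
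two general members meet only in $Z$. Hence $a^2=n\leq 2a$, that is, $a=2$ and
$n=4$. Thus $(I_Z)_2$ is a pencil of singular conics without fixed component. By
Bertini's theorem they have a common singular point, and in suitable affine
coordinates the pencil is spanned by $x^2$ and $y^2$. We can write
\[
w=\alpha\,\partial_x\partial_y+\beta\,\partial_x+\gamma\,\partial_y+\epsilon,
\qquad\alpha\neq 0,
\]
with all terms evaluated at the origin. The identity
$4\partial_x\partial_y=(\partial_x+\partial_y)^2-(\partial_x-\partial_y)^2$ shows
that $w$ is a sum of two weights of length $3$, supported on the lines $x=\pm y$.
Here $d\geq n=4$. By Corollary \ref{any} with $g=0$, each of them represents a
form of rank at most $d-1$. So $\rk F\leq 2d-2$, which is the required bound.\qed

\begin{example}
{\rm The monomial $xy^iz^j$ with $1\leq i\leq j$ and $j\geq 2$ is represented by a
weight whose scheme is defined by $(x^2,y^{i+1})$. If $i<j$, Proposition
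\ref{short} applies with $a=i+1$ and gives the bound $(i+1)(j+1)$. This is the
exact rank \cite{CCG}.}
\end{example}

To deal with the remaining schemes we modify a weight along the line
$\ell=\{x=0\}$. For any weight $w$, the scheme $Z(xw)$ is the residual of $Z(w)$
with respect to $\ell$. Thus $Z(xw)\subset Z(w)$, and
\begin{equation}\label{residual}
|w|=|xw|+\len(Z(w)\cap\ell).
\end{equation}

\begin{lemma}\label{line}
Let $w$ be a weight on $\PP^2$, and let $E$ be the divisor $Z(xw)\cap\ell$ on
$\ell$. There is a weight $w_0$, concentrated at the points of $Z(xw)$, with
$xw_0=xw$ and with the following property. If $A$ is an effective divisor on
$\ell$, and $\lambda$ is a weight on $\ell$ with $Z(\lambda)\leq 2E+A$, then
\[
E\leq Z(w_0+\lambda)\cap\ell\leq E+A .
\]
\end{lemma}

\prf At the points of $Z(w)$ outside $\ell$ we put $w_0=w$. Let $p\in\ell$, and
let $x,y$ be local coordinates in the local ring $\cO$ of $\PP^2$ at $p$. Denote
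by $\sigma$ and $\alpha$ the multiplicities of $p$ in $E$ and in $A$. The
annihilator of $xw$ contains an element $u$ whose restriction to $\ell$ has order
$\sigma$ at $p$. If $p\notin E$, then $u$ is a unit.

The function $x$ is not a zero divisor in $\cO/u\cO$, and the ideal it generates
there has finite codimension. So the functional $xh\mapsto(xw)(h)$ is well defined
on this ideal, and any extension of it to $\cO/u\cO$ is a weight $w_0$ at $p$ with
\[
uw_0=0,\qquad xw_0=xw .
\]
The weight $y^\alpha u\lambda$ is killed by $x$ and by $y^\sigma$. Its scheme is
therefore contained in $E\subset Z(xw)$. By Remark \ref{gor} there is an
$h\in\cO$ with
\[
y^\alpha u\,(w_0+\lambda)=y^\alpha u\lambda=h\,xw=hx\,(w_0+\lambda).
\]
Thus $y^\alpha u-hx$ annihilates $w_0+\lambda$, and it has order $\alpha+\sigma$
on $\ell$. This gives the second inequality. The first one holds because
$x(w_0+\lambda)=xw$.\qed

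\begin{proposition}\label{smallc}
If $c(F)\leq d$, then $\rk F\leq\tau$.
\end{proposition}

\prf Let $w$ be a weight of length $n=c(F)$ representing $F$. If $Z(w)$ meets
every line in length at most $a=\lceil n/2\rceil$, then Proposition \ref{short}
gives
\[
\rk F\leq a(d+1-a)+(2a-n)\leq\tau .
\]
Otherwise we may assume that $s=\len(Z(w)\cap\ell)\geq n/2+1$. Put $Z'=Z(xw)$. By
(\ref{residual}) its length is $t=n-s$, and
\[
s\geq t+2,\qquad d\geq 2t+2 .
\]
If $t=0$, then $F$ is a binary form and $\rk F\leq d\leq\tau$. Suppose that
$t\geq 2$ and that $Z'$ lies on a line $\ell'\neq\ell$. Then $\ell\cup\ell'$ is
apolar to $F$, so $F$ is a sum of two binary forms, and $\rk F\leq 2d\leq\tau$
since $d\geq 6$. We exclude these two cases from now on.

Let $E=Z'\cap\ell$ and $\sigma=\deg E\leq t$, and take $w_0$ as in Lemma
\ref{line}. The weight $w-w_0$ is killed by $x$, so it represents a functional $H$
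on $H^0(\cO_\ell(d))$. Let $H'$ be the restriction of $H$ to
$H^0(\cO_\ell(d)(-2E))$. It is a binary form of degree $d-2\sigma\geq 2$. A
divisor $A$ is apolar to $H'$ if and only if $H$ is represented by a weight
$\lambda$ with $Z(\lambda)\leq 2E+A$. In that case $w_0+\lambda$ represents $F$,
and its length is at most $t+\sigma+\deg A$, by Lemma \ref{line} and
(\ref{residual}). The minimality of $n=t+s$ now shows that
\[
c':=c(H')\geq s-\sigma\geq t-\sigma+2 .
\]
In particular $H'\neq 0$. By Theorem \ref{sylv}, $H'$ has a reduced apolar divisor
of degree $d-2\sigma+2-c'$ which is disjoint from $E$. Therefore $F$ is
represented by a weight
\[
w_0+\lambda+\lambda_1+\cdots+\lambda_m .
\]
Here $Z(\lambda)\leq 2E$, the $\lambda_i$ are non-zero weights of length one at
distinct points $q_i\in\ell\setminus E$, and
\[
t-\sigma\leq c'\leq m\leq d-2\sigma+2-c'\leq d-t-\sigma .
\]

Let $F_1$ be the form represented by
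$w_1=w_0+\lambda+\lambda_1+\cdots+\lambda_{t-\sigma}$. The number of omitted terms
is $m-(t-\sigma)\leq d-2t$, so that
\begin{equation}\label{rest}
\rk F\leq\rk F_1+d-2t .
\end{equation}
By Lemma \ref{line} with $A=0$, the scheme $Z(w_1)$ meets $\ell$ in
$E+q_1+\cdots+q_{t-\sigma}$, which has length $t$. Its residual is $Z'$, and hence
$|w_1|=2t$. We claim that
\[
\rk F_1\leq t(d+1-t).
\]
If $t=1$, then $Z(w_1)$ lies on a line, and the claim follows from Theorem
\ref{sylv}. If $t\geq 2$, then $Z'$ is not contained in any line $\ell'\neq\ell$,
and so
\[
\len(Z(w_1)\cap\ell')\leq 1+\len(Z'\cap\ell')\leq t .
\]
The claim is then Proposition \ref{short} with $a=t$. Combining it with
(\ref{rest}), we obtain
\[
\rk F\leq t(d+1-t)+d-2t=(t+1)(d-t)\leq\tau-1 ,
\]
and the proof is complete.\qed

Propositions \ref{large} and \ref{smallc} together yield

\begin{theorem}\label{upper}
Every ternary form of degree $d\geq 3$ has rank at most
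$\lfloor(d^2+2d+5)/4\rfloor$.\qed
\end{theorem}

\section{The maximal rank}

\subsection{Forms attaining the bound}

The lower bound is due to Buczy\'nski and Teitler \cite{BuT} for odd $d$, and to
De Paris \cite{DP4} for even $d$. For completeness we include a proof. Like
theirs, it refines the method of \cite{CCG}. We denote by $[x^iy^jz^k]$ the
elements of the basis dual to the monomial basis of $S$.

\begin{proposition}\label{lower}
Let $d\geq 2$ and $t=\lfloor d/2\rfloor$. The form
\[
F=[xy^{t-1}z^{d-t}]+[y^{2t}z^{d-2t}]
\]
has rank at least $t(d+1-t)+(d+1-2t)=\lfloor(d^2+2d+5)/4\rfloor$.
\end{proposition}

\prf Consider a decomposition of $F$, and suppose that $j$ of its points lie on
$\ell=\{x=0\}$. Let $\Gamma$ be the set of the other points, and $\Phi$ the sum of
the corresponding terms. Then $x\circ\Phi=x\circ F=[y^{t-1}z^{d-t}]$. The apolar
ideal of this form is $J=(x,y^t,z^{d+1-t})$, so $\Phi^\perp+(x)\subset J$. Since
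$x$ does not vanish at any point of $\Gamma$,
\[
\#\Gamma=\dim S/(I_\Gamma+(x))\geq\dim S/(\Phi^\perp+(x))=t(d+1-t)+\varepsilon,
\]
where $\varepsilon=\dim J/(\Phi^\perp+(x))$. We have to show that
$j+\varepsilon\geq d+1-2t$. The right hand side is $1$ for even $d$ and $2$ for
odd $d$.

Put $\Psi=y^{2t}\circ\Phi$. Because $xy^t\in\Phi^\perp$, the relation
$y^th\in\Phi^\perp+(x)$ implies $h\circ\Psi=0$. If $j=0$, then
$\Psi=[z^{d-2t}]$. So $y^t$ is not in $\Phi^\perp+(x)$, and for odd $d$ neither is
$y^tz$. This gives $\varepsilon\geq d+1-2t$.

The only remaining case is that $d$ is odd and $j=1$. Let $q$ be the point on
$\ell$. Then $\Psi$ is the difference of $[z]$ and a multiple of the evaluation at
$q$, and this multiple is zero if $y(q)=0$. If $y(q)\neq 0$, the evaluation at $q$
is not proportional to $[z]$. Hence $\Psi\neq 0$ and $\varepsilon\geq 1$.\qed

A ternary quadric has rank at most $3$. From \ref{upper} and \ref{lower} we
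therefore obtain our main result.

\begin{theorem}\label{main}
For every $d\geq 2$, the maximal Waring rank of complex ternary forms of degree
$d$ is
\[
\rmax(3,d)=\left\lfloor\frac{d^2+2d+5}{4}\right\rfloor .
\]
\end{theorem}

\begin{remark}
{\rm For fixed $d$ the theorem is a first order statement about the ground field.
By the Lefschetz principle it holds over every algebraically closed field of
characteristic zero.}
\end{remark}

\subsection{List of values in low degrees}

The table compares $\rmax(3,d)$ with the generic rank \cite{AH}, with the largest
rank of a monomial \cite{CCG}, and with the general upper bound of \cite{DP3}. The
values of $\rmax(3,d)$ for $d\leq 5$ agree with those quoted in the introduction.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$d$ & generic rank & monomials & $\rmax(3,d)$ & bound of \cite{DP3}\\ \hline
2 & 3 & 2 & 3 & 4\\
3 & 4 & 4 & 5 & 7\\
4 & 6 & 6 & 7 & 10\\
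5 & 7 & 9 & 10 & 14\\ \hline
6 & 10 & 12 & 13 & 18\\
7 & 12 & 16 & 17 & 23\\
8 & 15 & 20 & 21 & 28\\
9 & 19 & 25 & 26 & 34\\
10 & 22 & 30 & 31 & 40\\
11 & 26 & 36 & 37 & 47\\
12 & 31 & 42 & 43 & 54\\ \hline
\end{tabular}
\end{center}

\end{document}
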